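\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator\vol{vol}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Ort{O}
\DeclareMathOperator\Ric{Ric}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\w{\wedge}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Coassociative fibrations and compact inhomogeneous\\ extremally Ricci-pinched $G_2$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct compact extremally Ricci-pinched (ERP) $G_2$ manifolds which are not locally homogeneous.
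They come from a general existence theorem. Over a closed 3-manifold which is neither Seifert fibred nor Sol, a flat $T^4$-bundle has an ERP structure with coassociative fibres if and only if it has a closed $G_2$ structure with coassociative fibres.
Both properties are equivalent to asphericity of the base together with a numerical condition on the monodromy.
We verify this condition for infinitely many non-commensurable bundles over hyperbolic 3-manifolds, and for bundles over non-geometric 3-manifolds.
\end{abstract}

\section{Introduction}\label{s:intro}
The subject of this paper is the existence of canonical closed $G_2$ structures on compact 7-manifolds, when the torsion does not vanish.
It brings together two themes.

\paragraph{Canonical closed $\mathbf{G_2}$ structures.}
Let $\phi$ be a closed $G_2$ structure on a compact manifold $M$. Bryant \cite{Bryant} proved that its trace-free Ricci tensor and its scalar curvature satisfy
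$$\int_M|\Ric_0|^2\vol\geq\frac{4}{21}\int_M s^2\vol,$$
with equality exactly when the torsion form $\tau_2$ solves
\begin{equation}\label{eq:erp}
d\tau_2=\frac16\left(|\tau_2|^2\phi+\star(\tau_2\w\tau_2)\right).
\end{equation}
Solutions with $\tau_2\neq0$ are called \emph{extremally Ricci-pinched} (ERP). Their metrics are as close to Einstein as the torsion allows. On compact manifolds they are also the only solutions of Bryant's quadratic condition with non-zero torsion.

Equation \eqref{eq:erp} is highly overdetermined. The first solutions, due to Bryant and to Lauret \cite{Lauret}, are homogeneous. Ball \cite{Ball} classified the homogeneous solutions and found a complete, non-compact, inhomogeneous one. The compact examples in the literature, such as those of \cite{KathLauret,Ball}, are all locally homogeneous; see \cite[Section 3]{Kennon} for a recent account. This leaves open the basic question: does compactness force local homogeneity, or is there an actual existence theory for ERP structures?

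\paragraph{Coassociative fibrations.}
The standard ERP examples are fibred by coassociative tori. Pacini and Raffero \cite[Section 5]{PR} use them to test their variation formulae, which apply to any coassociative fibration of a closed $G_2$ manifold. Having such a fibration looks like a much weaker property than solving \eqref{eq:erp}: it is an open condition on closed 3-forms vanishing along the fibres.

\medskip

Our main results show that the two themes nearly coincide, and answer the question above.
\begin{enumerate}[1.]
\item Theorem \ref{thm:main} concerns $T^4$-bundles over a closed 3-manifold whose fundamental group has no non-trivial abelian normal subgroup. If such a bundle carries a closed $G_2$ structure with coassociative fibres, then the flat bundle with the same monodromy carries an ERP structure. No symmetry is assumed of the initial structure. The existence of either structure is equivalent to a topological condition: the base is aspherical, and the fibre has a class $x\in H^2(T^4;\R)$ whose cup products with its monodromy translates tend to $-\infty$.
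\item Theorem \ref{thm:examples} provides infinitely many pairwise non-commensurable compact ERP manifolds whose metrics are not locally homogeneous. They fibre over closed hyperbolic 3-manifolds.
\end{enumerate}

The proofs build on earlier work in the following ways.
\begin{enumerate}[$\bullet$]
\item The description of coassociative fibrations by spacelike submanifolds is due to Baraglia \cite{Baraglia} and Donaldson \cite{Donaldson}. Ball \cite{Ball} discovered that maximal submanifolds of the quadric in $\R^{3,3}$ give ERP structures. Our analytic input is the solution of the corresponding Plateau problem by Seppi, Smith and Toulisse \cite{SST}.
\item Cocompact actions on spacelike submanifolds of quadrics are studied by Beyrer and Kassel \cite{BK}. A closed $G_2$ structure only gives an affine action on a submanifold of flat space, and passing to a linear action on the quadric is the main step in Theorem \ref{thm:main}. Its Lorentzian counterpart belongs to the classification of flat spacetimes, see \cite{Barbot}.
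\item The use of reflection groups in indefinite signature follows Danciger, Gu\'eritaud and Kassel \cite{DGK} and Lee and Marquis \cite{LM}. We face an extra arithmetic constraint, since the monodromy must preserve a lattice in $\R^4$. Hyperbolic 3-manifold groups in $\SL(4,\Z)$ are known from a different source, convex projective geometry \cite{ADLM,Lee}.
\end{enumerate}

Section \ref{s:fibrations} reviews the link with spacelike submanifolds. Section \ref{s:existence} proves the existence theorem and Section \ref{s:symmetries} gives a test for inhomogeneity. The last two sections contain the examples.

\section{Fibrations and spacelike submanifolds}\label{s:fibrations}
The material in this section is known. We include the short proofs to fix conventions. All manifolds are connected.

\paragraph{The linear setting.}
As in \cite{Bryant}, the pointwise models of $\phi$ and $\psi=\star\phi$ are
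\begin{equation}\label{eq:model}
\phi=e^{123}+\sum_{i=1}^3e^i\w\omega_i,\qquad
\psi=e^{4567}+e^{23}\w\omega_1+e^{31}\w\omega_2+e^{12}\w\omega_3,
\end{equation}
where $\omega_1=e^{45}+e^{67}$, $\omega_2=e^{46}-e^{57}$, $\omega_3=-e^{47}-e^{56}$.
If $d\phi=0$, then $\tau_2$ is the unique 2-form such that $d\psi=\tau_2\w\phi$.
A 4-fold $\Sigma$ is coassociative if $\phi_{|\Sigma}=0$. It is then oriented by $\psi$, and $Z\mapsto\iota_Z\phi_{|\Sigma}$ identifies its normal bundle with $\Lambda^2_+(\Sigma)$.

Let $\vol_0$ be the standard volume form of $\R^4$ and let $T^4=\R^4/\Z^4$. Set
$$V\coloneqq\Lambda^2(\R^4)^*=H^2(T^4;\R),\qquad v\w w=2\la v,w\ra\vol_0 .$$
The form $\la\cdot,\cdot\ra$ has signature $(3,3)$ and is invariant under $\SL(4,\R)$. Over $\Q$ it is \emph{split}, i.e., a sum of three hyperbolic planes. Each positive 3-plane in $V$ is the space of self-dual forms of a unique Euclidean metric with volume form $\vol_0$. The positive 3-planes thus form the symmetric space $X\coloneqq\SL(4,\R)/\SO(4)$.

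Fix an orthogonal splitting $V=V_+\oplus V_-$ into definite subspaces, so that $\la v,v\ra=|v_+|^2-|v_-|^2$. An immersion into $V$ is \emph{spacelike} if the induced metric is positive definite.

\begin{lem}\label{l:graph}
A complete spacelike immersion of a $3$-manifold into $V$ is a diffeomorphism onto the graph of a map $f:V_+\to V_-$ with $\|df\|<1$. In particular, $\la v-w,v-w\ra>0$ for distinct points $v,w$ of its image.
\end{lem}
\begin{proof}
The projection to $V_+$ is a local diffeomorphism which does not decrease lengths. By completeness it is a covering, hence a diffeomorphism. The bound on the operator norm $\|df\|$ is the spacelike condition.
\end{proof}

\paragraph{The period map.}
Let $\pi:M\to B$ be a smooth bundle with oriented $T^4$ fibres over a closed 3-manifold. Write $\Gamma=\pi_1(B)$ and let $\rho:\Gamma\to\SL(4,\Z)$ be the monodromy on the first homology of the fibre. We denote the induced linear action on $V$ by $v\mapsto\gamma v$. When we say that the fibres are coassociative, we mean that they are so with their given orientation.

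\begin{lem}[cf.~\cite{Baraglia,Donaldson}]\label{l:period}
Assume $M$ has a closed $G_2$ structure with coassociative fibres. Then there are a complete spacelike embedding $u:\tilde B\to V$ and vectors $t_\gamma\in V$ such that
$$u(\gamma p)=\gamma u(p)+t_\gamma\qquad\text{for all }\gamma\in\Gamma,\ p\in\tilde B.$$
In particular, $B$ is aspherical.
\end{lem}
\begin{proof}
Given $z\in T_bB$, let $Z$ be its normal lift along the fibre $\Sigma_b$. Over a ball in $B$ we can write $\phi=d\beta$, because $\phi$ is closed and vanishes on a fibre. Each $\beta_{|\Sigma_b}$ is closed and, by Cartan's formula, the derivative of its class in the direction $z$ is $[\iota_Z\phi_{|\Sigma_b}]$. Thus $z\mapsto[\iota_Z\phi_{|\Sigma_b}]$ defines a closed equivariant $V$-valued 1-form on $\tilde B$. Let $u$ be a primitive.

For $z\neq0$ the form $\iota_Z\phi_{|\Sigma_b}$ is self-dual and non-zero, so its class has positive square. Hence $u$ is a spacelike immersion. The induced metric descends to $B$, so it is complete and Lemma \ref{l:graph} applies.
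\end{proof}

\paragraph{ERP structures from maximal submanifolds.}
Let $S\subset V$ be a spacelike 3-dimensional submanifold. Its position vector $u$ can be viewed as a 2-form on $S\times\R^4$. At a point of $S$, choose a basis $e^4,\dots,e^7$ of $(\R^4)^*$ such that $e^{4567}=\vol_0$ and $\omega_1,\omega_2,\omega_3$ span the tangent space. The $\omega_i$ are orthonormal; let $e^1,e^2,e^3$ be the dual coframe. Two such choices differ by $\SO(4)$, so $\mu\coloneqq e^{123}$ is a well-defined volume form on $S$. Since $du=\sum e^i\w\omega_i$, the form
$$\phi_S\coloneqq\mu+du$$
is a closed $G_2$ structure on $S\times\R^4$ with coassociative fibres $\{p\}\times\R^4$. It is invariant under translations of $\R^4$, and under the diagonal action of any element of $\SL(4,\R)$ preserving $S$. Its metric is $g_S+G$, where $G:S\to X$ is the Gauss map.

Now assume $S$ lies in the quadric $Q\coloneqq\{v:\la v,v\ra=-1\}$. With $\Delta$ the trace of the Hessian on $S$, we then have $\la\Delta u,u\ra=-3$. One says that $S$ is \emph{maximal} if its mean curvature in $Q$ vanishes, i.e., if $\Delta u=3u$.

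\begin{prop}[Ball \cite{Ball}]\label{prop:ball}
If $S\subset Q$ is maximal, then $\phi_S$ is ERP. Moreover $\tau_2=3u$ and $\Ric=-3g_S$.
\end{prop}
\begin{proof}
By \eqref{eq:model}, $\psi=\vol_0+\star_Sdu$, so $d\psi=\mu\w\Delta u=3u\w\mu$. The vector $u$ is normal to $S$, so $u\w du=0$. Hence $d\psi=3u\w\phi_S$ and $\tau_2=3u$. The form $u$ is anti-self-dual with $u\w u=-2\vol_0$, which gives
$$|\tau_2|^2=18,\qquad\star(\tau_2\w\tau_2)=-18\mu,\qquad d\tau_2=3(\phi_S-\mu).$$
This proves \eqref{eq:erp}.

Any closed $G_2$ structure satisfies $\mathrm{i}(\Ric)=\star(\tau_2\w\tau_2)-2d\tau_2$, where $\mathrm{i}$ is Bryant's injection of symmetric tensors into 3-forms, see \cite[Section 3]{PR}. Here the right hand side is $-6\phi_S-12\mu$, while $\mathrm{i}(g_S)=6\mu+2du=2\phi_S+4\mu$.
\end{proof}

\begin{remark*}
A totally geodesic $S=\HH^3\subset\R^{3,1}\subset V$ gives Bryant's homogeneous example. Although it is often listed among the sources of compact examples, it does not yield a torus bundle over a closed quotient of $\HH^3$.

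Indeed, suppose $\Gamma\subset\SL(4,\Z)$ acts cocompactly on $S$. After passing to a subgroup of index at most 2, the fixed space of $[\Gamma,\Gamma]$ is $(\R^{3,1})^\perp$. Hence $\R^{3,1}$ is a rational subspace. It meets every rational isotropic 3-plane of $V$, so it contains a non-zero rational null vector. Its group of integral isometries then has a cusp, a contradiction.
\end{remark*}

\section{The existence theorem}\label{s:existence}
We can now introduce the condition which governs existence.

\begin{definition}
A homomorphism $\rho:\Gamma\to\SL(4,\Z)$ is \emph{admissible} if there is $x\in V$ such that $\la\gamma x,x\ra\to-\infty$ as $\gamma$ leaves the finite subsets of $\Gamma$.
\end{definition}

\paragraph{From admissibility to ERP structures.}
Let $\HH^{3,2}=Q/\{\pm1\}$. Its boundary $\partial\HH^{3,2}$ is the space of null lines in $V$. A topologically embedded 2-sphere in $\partial\HH^{3,2}$ is \emph{non-negative} if no three of its points span a subspace containing a negative definite plane. We use the following case of \cite[Theorem A]{SST}.

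\begin{thm*}[Seppi--Smith--Toulisse]
Every non-negative $2$-sphere in $\partial\HH^{3,2}$ is the asymptotic boundary of a unique complete maximal spacelike $3$-submanifold of $\HH^{3,2}$.
\end{thm*}

To produce the sphere we need a standard argument from coarse topology.

\begin{lem}\label{l:onto}
Let $B$ be a closed aspherical Riemannian $3$-manifold. Any continuous proper map $P:\tilde B\to\R^3$ whose fibres have uniformly bounded diameter is surjective.
\end{lem}
\begin{proof}
By cocompactness $\tilde B$ is uniformly contractible: each ball of radius $r$ contracts inside a concentric ball whose radius depends only on $r$.

The image $Y$ of $P$ is closed. By properness, it is covered by relatively open sets whose preimages have uniformly bounded diameter. After refining, we may assume the cover is locally finite and its nerve has dimension at most 3. Send each vertex of the nerve to a point of the corresponding preimage. By uniform contractibility we can extend this map over the skeleta, so that the simplices have images of uniformly bounded diameter. Composing with a partition of unity gives $h:Y\to\tilde B$ such that $h\circ P$ is at bounded distance from the identity.

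It follows that $h$ is proper and, again by uniform contractibility, that $h\circ P$ is properly homotopic to the identity. Hence the compactly supported \v Cech group $H^3_c(Y)$ surjects onto $H^3_c(\tilde B)=\Z$. This group vanishes for every closed subset $Y\neq\R^3$.
\end{proof}

\begin{prop}\label{prop:maximal}
Let $\Gamma$ be the fundamental group of a closed aspherical $3$-manifold $B$, and let $\rho$ be admissible. Then $\Gamma$ acts freely, properly and cocompactly on a complete maximal submanifold $S\subset Q$. Consequently $(S\times T^4)/\Gamma$ is a compact ERP manifold.
\end{prop}
\begin{proof}
Choose a compactly supported continuous function $\chi\geq0$ on $\tilde B$ whose $\Gamma$-translates sum to 1. The map
$$F:\tilde B\to V,\qquad F(p)\coloneqq\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}p)\,\gamma x,$$
is equivariant, so $\la F(p),F(p)\ra$ is bounded. By admissibility, $\la F(p),F(q)\ra$ is bounded above and tends to $-\infty$ as $d(p,q)\to\infty$. Thus
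\begin{equation}\label{eq:far}
\la F(p)-F(q),F(p)-F(q)\ra\to+\infty\qquad\text{as }d(p,q)\to\infty.
\end{equation}
We proceed in three steps.
\begin{enumerate}[1.]
\item By \eqref{eq:far}, the component $F_+:\tilde B\to V_+$ satisfies the hypotheses of Lemma \ref{l:onto}, so it is surjective. Let $\Lambda$ be the set of limits of $F(p)/|F_+(p)|$ as $p\to\infty$. It is a closed subset of the product $S^2\times S^2$ of the unit spheres in $V_\pm$, and it projects onto the first factor. The set of rays through $\Lambda$ is $\Gamma$-invariant.

For $v,w\in\Lambda$ we have $\la v,w\ra\leq0$, which means $|v_--w_-|\leq|v_+-w_+|$. Hence $\Lambda$ is the graph of a 1-Lipschitz map $S^2\to S^2$.

\item We also have $\la v,F(p)\ra\leq0$ for all $v\in\Lambda$, $p\in\tilde B$. Suppose $v$ and $-v$ both lie in $\Lambda$. Then $F$ takes values in $v^\perp$. The space $v^\perp/\R v$ has signature $(2,2)$. Projecting it orthogonally onto a positive plane gives a map $\tilde B\to\R^2\subset\R^3$ which, by \eqref{eq:far}, contradicts Lemma \ref{l:onto}. So $\Lambda\cap(-\Lambda)=\emptyset$, and $\Lambda$ embeds in $\partial\HH^{3,2}$.

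The Gram matrix of three vectors of $\Lambda$ has zero diagonal and non-positive entries. Its trace is zero and its determinant is non-positive, so it cannot have two negative eigenvalues. The sphere is therefore non-negative.

\item Consider the maximal submanifold of $\HH^{3,2}$ which it bounds. By uniqueness, this is $\Gamma$-invariant. By Lemma \ref{l:graph}, each component of its preimage in $Q$ is an entire graph containing no pair $v,-v$. There are thus two components, $S$ and $-S$. The set of limit rays of $S$ is connected, so it is given by one of $\Lambda$, $-\Lambda$, and that of $-S$ by the other. It follows that $\Gamma$ preserves $S$.

Admissibility implies that $\ker\rho$ is finite. The Gauss map $S\to X$ is equivariant and $\SL(4,\Z)$ acts properly on $X$, so $\Gamma$ acts properly on $S$. The action is free because $\Gamma$ is torsion-free. Finally, $S/\Gamma$ is a 3-manifold homotopy equivalent to $B$. Hence $H_3(S/\Gamma;\Z/2)\neq0$ and $S/\Gamma$ is closed.
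\end{enumerate}
The last statement follows from Proposition \ref{prop:ball}.
\end{proof}

\paragraph{From closed structures to admissibility.}
We now need to remove the translations $t_\gamma$ from Lemma \ref{l:period}. The flat 7-torus shows that this is not always possible. We shall assume
\begin{equation}\label{eq:hyp}
\text{$\Gamma$ has no non-trivial abelian normal subgroup.}
\end{equation}
It then has no non-trivial solvable normal subgroup, as one sees from the derived series. By geometrization, the closed aspherical 3-manifolds excluded by \eqref{eq:hyp} are those with Seifert or Sol geometry.

In the next two statements we work in the setting of Lemma \ref{l:period}, and assume \eqref{eq:hyp}. Notice that $\rho$ is injective, because its kernel acts faithfully on $u(\tilde B)$ by translations and is thus abelian.

\begin{lem}\label{l:isotropic}
$\Gamma$ preserves no isotropic subspace of $V$ of dimension at least $2$.
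\end{lem}
\begin{proof}
We begin with an observation. Suppose $\Gamma$ acts faithfully on $\Z^n$ and preserves a real line. The fixed space $E_0\subset\R^n$ of $[\Gamma,\Gamma]$ is rational, invariant, and contains that line. The kernel of the action on $\R^n/E_0$ is solvable, hence trivial. Now $\Gamma$ has cohomological dimension 3, while $\GL(2,\Z)$ is virtually free. Therefore
\begin{equation}\label{eq:rank}
n-\dim E_0\geq3.
\end{equation}

The isotropic 3-planes of $V$ form two families, and an isotropic 2-plane lies in exactly one member of each. If the lemma fails, $\Gamma$ thus preserves an isotropic 3-plane $L$. Taking $E$ to be either $\R^4$ or its dual, we can write $V=\Lambda^2E$ and $L=\ell\w E$ for an invariant line $\ell\subset E$. By \eqref{eq:rank} we have $E_0=\ell$, so $\Gamma$ acts faithfully on a lattice in $E/\ell$. Applying \eqref{eq:rank} to $E/\ell$ and to its dual shows that $E/\ell$ is irreducible. We conclude that $\Gamma$ acts on $V/L=\Lambda^2(E/\ell)$ irreducibly and with determinant $\pm1$.

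By Lemma \ref{l:graph}, $u(\tilde B)$ projects diffeomorphically onto an open set $D\subset V/L$. The affine action of $\Gamma$ on $D$ is proper and cocompact.

We claim that $D$ is convex. Identify $V$ with $\R^3\oplus\R^3$ so that $L$ is the second summand and the quadratic form is $(a,b)\mapsto a\cdot b$. Lemma \ref{l:graph} says that $u(\tilde B)$ is a monotone set. It is maximal among monotone sets, because any other point of $V$ differs from one of its points by a non-zero vector of $V_-$. By Minty's theorem \cite{Minty}, the first projection of a maximal monotone set contains the interior of its convex hull. Since $D$ is open, the claim follows.

The directions of the lines contained in $D$ form an invariant subspace, so there are two cases.
\begin{enumerate}[1.]
\item $D=V/L$. A group acting properly, cocompactly and affinely on $\R^3$ is virtually solvable \cite{FG}. This contradicts \eqref{eq:hyp}.
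\item $D$ contains no line. For $a\in D$, let $\nu(a)$ be the volume of the polar body $\{\xi:\xi(a'-a)\leq1\text{ for all }a'\in D\}$. This function is continuous and $\Gamma$-invariant, hence bounded. As $a$ approaches a point of $\partial D$, the polar bodies contain a fixed open ball, because $D$ contains no line. They also contain larger and larger multiples of a supporting functional. Thus $\nu(a)\to\infty$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\begin{prop}\label{prop:admissible}
The monodromy $\rho$ is admissible.
\end{prop}
\begin{proof}
Translating $u$, we may assume that $u(\tilde B)$ is the graph of a 1-Lipschitz map $f$ with $f(0)=0$. The rescaled graph $R^{-1}u(\tilde B)$ is invariant under the maps $v\mapsto\gamma v+t_\gamma/R$. By Arzel\`a--Ascoli, along a sequence $R\to\infty$ these graphs converge to an entire 1-Lipschitz graph $C$, which is invariant under the linear action. For $v,w\in C$ the vector $\gamma v-w$ has non-negative square, i.e.,
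\begin{equation}\label{eq:bound}
2\la\gamma v,w\ra\leq\la v,v\ra+\la w,w\ra\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

Let $V'$ be the span of $C$, let $U\coloneqq V'\cap V'^\perp$ and $k\coloneqq\dim U$. The subspace $U$ is isotropic and invariant, so $k\leq1$ by Lemma \ref{l:isotropic}. Write $V'=U\oplus V'_+\oplus V'_-$ orthogonally, with $V'_\pm$ definite. The projection of $C$ to $U\oplus V'_+$ is injective, so $\dim V'_+\geq3-k$ by invariance of domain. Since $U^\perp/U$ has signature $(3-k,3-k)$, the orthogonal complement of $V'/U$ in $U^\perp/U$ is negative definite.

Choose a basis $v_1,\dots,v_m$ of $V'$ inside $C$, and set $x\coloneqq\sum v_i$. Then
$$\la\gamma x,x\ra=\sum_{i,j}\la\gamma v_i,v_j\ra,$$
and by \eqref{eq:bound} each summand is bounded above independently of $\gamma$. On the set $\Gamma_N\coloneqq\{\gamma:\la\gamma x,x\ra\geq-N\}$, each summand is therefore bounded on both sides. Hence $\Gamma_N$ has bounded image in $\Ort(V'/U)$. By the previous paragraph, it has bounded image in $\Ort(U^\perp/U)$.

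It remains to show that $\Gamma\to\Ort(U^\perp/U)$ has finite kernel and discrete image, so that each $\Gamma_N$ is finite. If $k=0$ this holds because $\rho$ embeds $\Gamma$ in $\SL(4,\Z)$.

If $k=1$, let $K$ be the stabilizer of $U$ in $\SL(4,\R)$. The homomorphism $K\to\Ort(U^\perp/U)$ has closed image, and its kernel is solvable with finitely many components. Let $R$ be the identity component of this kernel. Auslander's theorem \cite[Theorem 8.24]{Rag} states that, if a discrete subgroup is projected modulo a closed connected solvable normal subgroup, then the closure of its image has solvable identity component. Let $A\subset K/R$ be this component. Its preimage in $\Gamma$ is solvable and normal, hence trivial, and has dense image in $A$. So $A$ is trivial, and $\Gamma$ embeds in $K/R$ as a discrete subgroup.
\end{proof}

Given $\rho:\pi_1(B)\to\SL(4,\Z)$, let $M_\rho\coloneqq(\tilde B\times T^4)/\pi_1(B)$ be the associated flat bundle. Combining the two directions gives our existence theorem.

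\begin{thm}\label{thm:main}
Let $B$ be a closed $3$-manifold whose fundamental group $\Gamma$ has no non-trivial abelian normal subgroup. For $\rho:\Gamma\to\SL(4,\Z)$, the following are equivalent.
\begin{enumerate}[(i)]
\item Some $T^4$-bundle over $B$ with monodromy $\rho$ has a closed $G_2$ structure with coassociative fibres.
\item $B$ is aspherical and $\rho$ is admissible.
\item $M_\rho$ has an ERP structure with flat coassociative fibres.
\end{enumerate}
\end{thm}
\begin{proof}
Lemma \ref{l:period} and Proposition \ref{prop:admissible} show that (i) implies (ii). Assume (ii) and take $S$ from Proposition \ref{prop:maximal}. Then $S/\Gamma$ is a closed aspherical 3-manifold, oriented by $\mu$, with fundamental group $\Gamma$. By geometrization, any isomorphism between the fundamental groups of closed orientable aspherical 3-manifolds is induced by a diffeomorphism \cite[Section 2.1]{AFW}. Hence $(S\times T^4)/\Gamma\cong M_\rho$, which gives (iii). Clearly (iii) implies (i).
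\end{proof}

\begin{remark*}
The theorem produces the ERP structure from the monodromy alone. We do not claim that it is a deformation of the structure in (i).
\end{remark*}

\section{Controlling the symmetries}\label{s:symmetries}
The submanifold $S$ is not explicit, so we need a way to detect inhomogeneity from $\rho$.

\begin{prop}\label{prop:symmetries}
In the setting of Proposition \ref{prop:maximal}, assume $\rho(\Gamma)$ is Zariski dense in $\SL(4,\R)$. Then the identity component of the isometry group of $S\times\R^4$ consists of the translations of $\R^4$. In particular, the metric on $(S\times T^4)/\Gamma$ is not locally homogeneous.
\end{prop}
\begin{proof}
By Proposition \ref{prop:ball}, the tangent spaces of the two factors are the eigenspaces of $\Ric$. Any isometry is therefore a product $f\times h$. The map $h$ is an isometry from $(\R^4,G(p))$ to $(\R^4,G(f(p)))$ for every $p\in S$. So it is affine, its linear part $A$ has determinant $\pm1$, and
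$$G\circ f=A\cdot G.$$

The linear parts of the identity component form a connected Lie subgroup of $\SL(4,\R)$, normalized by $\rho(\Gamma)$. By Zariski density its Lie algebra is an ideal, so the subgroup is trivial or all of $\SL(4,\R)$. The second option is impossible, because the subgroup preserves $G(S)$ while $\SL(4,\R)$ is transitive on the 9-dimensional space $X$.

Hence $G\circ f=G$ on the identity component. Now $dG$ is the second fundamental form $\mathrm{II}$ of $S\subset V$, and $\la\mathrm{II}(z,z),u\ra=-|z|^2$. Thus $G$ is an immersion. Its fibres are discrete, so $f$ is the identity.

The last statement follows because the universal cover of a compact locally homogeneous Riemannian manifold is homogeneous.
\end{proof}

\section{Example: hyperbolic bases}\label{s:hyperbolic}
It remains to find admissible representations. We obtain them from groups generated by six reflections.

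\paragraph{Reflection groups.}
Consider a symmetric bilinear form on $\Q^6$, with basis $\alpha_1,\dots,\alpha_6$ and integer Gram matrix $a_{ij}=\la\alpha_i,\alpha_j\ra$. Assume that each $a_{ii}$ is positive and even, and that for $i\neq j$
$$a_{ij}\leq0,\qquad 2a_{ij}/a_{ii}\in\Z,\qquad c_{ij}\coloneqq\frac{4a_{ij}^2}{a_{ii}a_{jj}}\neq4 .$$
Let $W$ be the group generated by the reflections $s_i(v)=v-2a_{ii}^{-1}\la v,\alpha_i\ra\alpha_i$. It preserves $\Z^6$. We use two standard facts \cite[Lemma 3.11, Proposition 3.13]{Kac}:
\begin{enumerate}[$\bullet$]
\item $W$ is a Coxeter group. The order of $s_is_j$ is $2,3,4,6$ if $c_{ij}=0,1,2,3$, and is infinite otherwise.
\item If $ws_i$ has greater word length than $w$, then $w\alpha_i$ is a non-negative integer combination of the $\alpha_j$.
\end{enumerate}

\begin{prop}\label{prop:coxeter}
Assume in addition that:
\begin{enumerate}[(i)]
\item the graph joining $i$ and $j$ whenever $a_{ij}\neq0$ is connected;
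\item the faces of a cube can be labelled by $1,\dots,6$ so that a set of the $s_i$ generates a finite group exactly when the corresponding faces have a common point;
\item the form is split over $\Q$.
\end{enumerate}
Then a finite index subgroup $\Gamma\subset W$ is the fundamental group of a closed aspherical $3$-manifold, and has an admissible Zariski dense representation in $\SL(4,\Z)$ inducing the given action on $\R^6\cong V$.
\end{prop}
\begin{proof}
There are three points to check.
\begin{enumerate}[1.]
\item By (iii) we can identify $\Q^6$ isometrically with the rational points of $V$. The map $\SL(4)\to\SO(V)$ is an isogeny over $\Q$, so it sends arithmetic subgroups to arithmetic subgroups \cite[Theorem 8.9]{Borel}. The level 3 congruence subgroup of $\SL(4,\Z)$ is torsion-free and injects into $\SO(V)$. Since $W$ preserves a lattice, the image meets $W$ in a subgroup $\Gamma$ of finite index. This defines $\rho$.

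By (ii) and Davis' construction \cite{Davis}, $W$ acts properly on a contractible 3-manifold with the cube as fundamental domain. The quotient by $\Gamma$ is closed and aspherical.

\item Define $x$ by $\la x,\alpha_i\ra=-a_{ii}/2\leq-1$. Then $s_ix=x+\alpha_i$. If $ws_i$ is longer than $w$, it follows that
$$\la ws_ix,x\ra=\la wx,x\ra+\la w\alpha_i,x\ra\leq\la wx,x\ra-1.$$
By induction $\la wx,x\ra\leq\la x,x\ra-\mathrm{length}(w)$, so $\rho$ is admissible.

\item Zariski density is a known phenomenon for reflection groups \cite{BH,ADLM}; here is a direct proof. Let $\mathfrak h\subset\mathfrak{so}(V)=\Lambda^2V$ be the Lie algebra of the Zariski closure of $W$. It is non-zero since $W$ is infinite. It is preserved by the projections $P_i\coloneqq(1-s_i)/2$ of $\Lambda^2V$ onto $\alpha_i\w V$. These have no common kernel, so $\mathfrak h$ contains some $\alpha_i\w v$ with $0\neq v\perp\alpha_i$.

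For $j\neq i$, the operator $P_iP_j$ fixes $\alpha_i\w\alpha_j$. It multiplies $\alpha_i\w z$ by $c_{ij}/4\neq1$ whenever $z\perp\alpha_i,\alpha_j$. Applying $P_iP_j-c_{ij}/4$ gives the implication
\begin{equation}\label{eq:move}
\alpha_i\w v\in\mathfrak h,\quad v\perp\alpha_i,\quad\la v,\alpha_j\ra\neq0\quad\Longrightarrow\quad\alpha_i\w\alpha_j\in\mathfrak h.
\end{equation}
By non-degeneracy, $\mathfrak h$ thus contains some $\alpha_i\w\alpha_j$. Now take $v=\alpha_j-(a_{ij}/a_{ii})\alpha_i$. If $k\neq i,j$ and $a_{jk}\neq0$, then $\la v,\alpha_k\ra=a_{jk}-a_{ij}a_{ik}/a_{ii}<0$, so $\alpha_i\w\alpha_k\in\mathfrak h$ by \eqref{eq:move}. We can therefore move either index along an edge of the graph, keeping the two distinct. By (i) we reach every unordered pair. Hence $\mathfrak h=\mathfrak{so}(V)\cong\mathfrak{sl}(4,\R)$, and the same holds for $\Gamma$.\qedhere
\end{enumerate}
\end{proof}

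Condition (iii) is the restrictive one. It requires the determinant to be minus a square, and imposes a further condition at each prime.

\paragraph{The Lambert cube.}
For an integer $y\geq3$, consider the Gram matrix
$$
\begin{pmatrix}
14&-7&0&0&0&-7y\\
-7&14&-7&0&0&0\\
0&-7&2&-1&0&0\\
0&0&-1&2&-7&0\\
0&0&0&-7&14&-7\\
-7y&0&0&0&-7&14
\end{pmatrix}.
$$
The non-zero $c_{ij}$ are
$$c_{12}=c_{34}=c_{56}=1,\qquad c_{23}=c_{45}=7,\qquad c_{16}=y^2 .$$
The graph is a hexagon, so (i) holds. Label the pairs of opposite faces of a cube by $\{2,3\}$, $\{4,5\}$, $\{6,1\}$. Opposite faces give infinite dihedral groups, and the three faces at a vertex give $(\Z/2)^3$ or $\mathfrak S_3\times\Z/2$. This is (ii).

As an abstract group, $W$ does not depend on $y$. It is the reflection group of the cube with dihedral angle $\pi/3$ along three mutually skew edges and right angles elsewhere. This is a Lambert cube, a compact polyhedron in $\HH^3$ \cite{Kellerhals}. Hence $W$ is isomorphic to a cocompact lattice in $\mathrm{Isom}(\HH^3)$.

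Let us now check (iii). The triples
$$(\alpha_3\pm\alpha_4,\ \alpha_2\pm\alpha_5,\ \alpha_1\pm\alpha_6)$$
span two orthogonal subspaces, with Gram matrices
$$2\begin{pmatrix}2\mp1&-7&0\\-7&14&-7\\0&-7&14\mp7y\end{pmatrix}.$$
The factor 2 does not affect (iii), so we omit it. Gram--Schmidt then gives the diagonal forms
$$\mathrm{diag}\left(1,\,-35,\,-\tfrac75(5y-11)\right),\qquad\mathrm{diag}\left(3,\,-\tfrac73,\,7(y+5)\right).$$
For odd $n$, the Fibonacci and Lucas numbers satisfy $5F_n^2-4=L_n^2$. Choose
\begin{equation}\label{eq:y}
y=9F_n^2-5=4,\ 31,\ 220,\ 1516,\ \dots\qquad(n=1,3,5,7,\dots).
\end{equation}
Then $y+5=(3F_n)^2$ and $5y-11=(3L_n)^2$. Removing square factors, our form becomes
$$\mathrm{diag}(1,3,7)\oplus\mathrm{diag}(-21,-35,-35).$$
With respect to $\mathrm{diag}(1,3,7)$, the vectors
$$(3,2,0),\qquad(2,-1,2),\qquad(4,-2,-1)$$
are orthogonal and have squares $21,35,35$. The form is thus the sum of a ternary form and its negative, so it is split.

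For each $y$ in \eqref{eq:y}, Propositions \ref{prop:coxeter} and \ref{prop:maximal} now give a compact ERP manifold $M_y=(S_y\times T^4)/\Gamma_y$. This leads to the following result.

\begin{thm}\label{thm:examples}
There exist infinitely many compact $7$-manifolds, with pairwise non-commensurable fundamental groups, which carry ERP structures whose metrics are not locally homogeneous. Each is fibred by flat coassociative tori over a closed hyperbolic $3$-manifold.
\end{thm}
\begin{proof}
By Theorem \ref{thm:main}, the base of $M_y$ is diffeomorphic to $\HH^3/\Gamma_y$. By Proposition \ref{prop:symmetries}, $M_y$ is not locally homogeneous. It remains to distinguish the groups $\pi_1(M_y)=\Z^4\rtimes\Gamma_y$.

For $\gamma\in W$ of infinite order, let $l(\gamma)$ be its translation length in $\HH^3$ and $r_y(\gamma)$ its spectral radius on $V$. Set
$$\kappa_y\coloneqq\sup_\gamma\frac{\log r_y(\gamma)}{l(\gamma)}.$$
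This is finite, because $W$ is quasi-isometric to $\HH^3$. The ratio is unchanged by taking powers, so $\kappa_y$ can be computed on any subgroup of finite index.

In a finite index subgroup of $\pi_1(M_y)$, the intersection with $\Z^4$ is the largest abelian normal subgroup. A commensuration between $\pi_1(M_y)$ and $\pi_1(M_{y'})$ therefore induces an isomorphism between finite index subgroups of $W$ which intertwines the two monodromies over $\Q$. By Mostow rigidity it also preserves $l$. Hence $\kappa_y=\kappa_{y'}$.

On the other hand, $s_1s_6$ has trace $y^2-2$ on the span of $\alpha_1,\alpha_6$, while $l(s_1s_6)$ does not depend on $y$. So $\kappa_y\to\infty$, and infinitely many commensurability classes occur.
\end{proof}

\begin{remark*}
The fibres are calibrated by the closed form $\vol_0$, so they minimize volume. None of them is totally geodesic, because $G$ is an immersion. For a variation through fibres, the two terms in the second variation formula of \cite[Theorem 3.4]{PR} must therefore cancel; the first is $\iota_Zd\tau_2\w\iota_Z\phi=6|Z|^2\vol_0$. The cancellation observed in \cite{PR} for the homogeneous examples thus persists without homogeneity.
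\end{remark*}

\begin{remark*}
By \cite{FR}, a compact ERP structure evolves for all positive and negative times under the Laplacian flow. Each $M_y$ thus carries an inhomogeneous eternal solution, namely $\mu+e^{3t}du$.
\end{remark*}

\section{Example: non-geometric bases}\label{s:nongeometric}
The base need not admit any locally homogeneous metric. To see this, denote the basis of $\Q^6$ by $p,p',q,q',a,b$, with opposite faces $\{p,p'\}$, $\{q,q'\}$, $\{a,b\}$. Let $p,q,a,b$ have square 2, let $p',q'$ have square 10, and set
$$\la p,p'\ra=\la q,q'\ra=-5 .$$
All other products vanish, except those listed below.

The span $V_0$ of $p,p',q,q'$ is rationally equivalent to $\mathrm{diag}(2,2,-10,-10)$. This is split, since $5=1^2+2^2$. Condition (iii) of Proposition \ref{prop:coxeter} therefore holds as soon as the plane $V_0^\perp$ has determinant minus a square. In both examples below the graph is a tree and the vertex groups are $(\Z/2)^3$, $\mathfrak S_3\times\Z/2$ or $\mathfrak S_4$, so (i) and (ii) hold.

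The square which separates the faces $a$ and $b$ has four right angles. In an orientable manifold cover of the cube it lifts to incompressible tori, along which we can cut the base.

\begin{example}
Set $\la a,p\ra=\la b,q\ra=-1$ and $\la a,b\ra=-5$. The projections of $a,b$ to $V_0^\perp$ have Gram matrix $\left(\begin{smallmatrix}4&-5\\-5&4\end{smallmatrix}\right)$, with determinant $-9$.

Each half of the cube is the product of a hyperbolic 2-orbifold with an interval. The interval joins $q$ to $q'$ in the half containing $a$, and $p$ to $p'$ in the other. The two Seifert fibrations do not match, so the base is a non-geometric graph manifold.
\end{example}

\begin{example}
Set $\la a,p\ra=\la a,q\ra=-1$ and $\la a,b\ra=-4$. The Gram matrix on $V_0^\perp$ is now $\left(\begin{smallmatrix}6&-4\\-4&2\end{smallmatrix}\right)$, with determinant $-4$.

The half containing $b$ is a collar of that face. The other half is the hyperbolic pyramid lying over the square $[0,\frac12]^2$ and above the unit hemisphere in the upper half-space, with its cusp removed. The base is thus a union of cusped hyperbolic pieces, glued along tori.
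\end{example}

In both cases, Propositions \ref{prop:coxeter}, \ref{prop:maximal} and \ref{prop:symmetries} give a compact ERP manifold which is not locally homogeneous.

\end{document}
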